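# Checking reflecting Brownian motions for positive recurrence is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Semimartingale reflecting Brownian motions (SRBMs) are diffusions in the orthant that model queueing networks in heavy traffic. Exact conditions for their positive recurrence are known up to dimension three. Finding such conditions in general is a long-standing problem.

We show that no effective criterion exists. Positive recurrence is undecidable in one fixed dimension, with fixed drift and covariance, and with a reflection matrix that is a P-matrix depending on one rational parameter. It is also undecidable whether all fluid paths converge to the origin, which was previously known only for paths from a prescribed state. The proof adapts the clean-and-retry reduction that Baier, Bertrand and Schnoebelen designed for lossy channel systems.

## 1. Introduction

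Semimartingale reflecting Brownian motions [Harrison and Reiman 1981; Taylor and Williams 1993] move like a Brownian motion inside the orthant $\mathbb R_+^d$ and are pushed in a fixed direction on each face. They are the standard heavy-traffic models of queueing networks [Williams 1995]. An SRBM is given by a drift $\theta$, a covariance matrix $\Sigma$ and a reflection matrix $R$. The first question about it is whether it is stable, that is, positive recurrent.

*Stability Criteria.* For the matrices arising from single-class networks, the criterion is $R^{-1}\theta<0$ [Harrison and Williams 1987]. Dimension two is understood [Hobson and Rogers 1993]. In dimension three, Bramson, Dai and Harrison [2010] proved that the sufficient conditions of El Kharroubi, Ben Tahar and Yaacoubi [2000] are necessary. In any dimension, it suffices that all noise-free trajectories, called fluid paths, converge to the origin [Dupuis and Williams 1994]. This condition is not necessary in dimension six [Bramson 2011].

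*Undecidability in Related Models.* Gamarnik [2002] proved that stability is undecidable for random walks in $\mathbb Z_+^d$ whose law can be chosen freely on each of the $2^d$ faces. Gamarnik and Katz [2009] treated deterministic queueing networks with finite buffers. The closest work is [Gamarnik and Katz 2015]. It simulates counter machines by fluid paths, and shows that convergence to the origin is undecidable when the initial state is part of the input.

To our knowledge, the problem has remained open both for SRBMs and for the set of all fluid paths. There are two obstacles. Stability concerns every initial state, including those that encode no machine configuration. Moreover, an SRBM has noise in every coordinate, so any simulation will make errors.

*Cleaning and Retrying.* Baier, Bertrand and Schnoebelen [2007] met similar obstacles in probabilistic lossy channel systems. Their analysis rests on an attractor, the configurations with empty channels, which is reached whatever happened before. Their undecidability proof cuts a run into attempts. After each attempt, a cleaning gadget empties the storage and the simulated system restarts. If the attempts can grow without bound, the risks attached to them are summable, and the run survives with positive probability.

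We use this scheme. Cleaning makes the initial state irrelevant, and growth makes the noise harmless. In their model a scheduler organizes the attempts. Here the reflection matrix has to do it.

*Our Contribution.* We construct an SRBM with an oscillator of some amplitude $S$. In each period it runs an entire counter-machine computation, on geometrically shrinking scales, and then erases it.

- If the machine halts, each period reduces $S$ by a fixed fraction, and the SRBM is positive recurrent.
- Otherwise, each period increases $S$ by order $\sqrt S$ on average, and the SRBM can escape to infinity.

Undecidability follows. So does the fact that, in high dimension, no finite system of polynomial inequalities describes the stable SRBMs.

Two further ingredients are borrowed. Our oscillators are the three-dimensional spirals studied in [Bernard and El Kharroubi 1991; Bramson et al. 2010]. Lemma 2.2 is a variant of the simulation of machines by neural networks [Siegelmann and Sontag 1995].

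*Outline of the Article.* Section 2 recalls the model. Section 3 defines our system and analyzes its components. Section 4 treats cleaning and a single attempt. Section 5 proves the undecidability results, and Section 6 concludes.

## 2. Reflecting Brownian motions

**The model.** Let $\Sigma$ be positive definite. An *SRBM* with data $(\theta,\Sigma,R)$ is a continuous adapted process in $\mathbb R_+^d$ satisfying
$$Z(t)=Z(0)+X(t)+RY(t).$$
Here $X$ is a Brownian motion relative to the filtration, with drift $\theta$, covariance $\Sigma$ and $X(0)=0$. The *regulator* $Y_i$ is continuous, adapted and nondecreasing, starts at $0$, and increases only when $Z_i=0$.

The SRBM exists from every initial state, and is unique in law, if $R$ is *completely-S* [Taylor and Williams 1993]. This means that each principal submatrix maps some positive vector to a positive vector. A *P-matrix* is a matrix whose principal minors are all positive. P-matrices are completely-S, are closed under inversion, and include the strictly diagonally dominant matrices with positive diagonal [Cottle et al. 1992].

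An SRBM is *positive recurrent* if, from every initial state, each neighborhood of the origin is reached in finite expected time.

**Fluid paths.** A *fluid path* is a continuous solution of the same equation with $X(t)=\theta t$.

**Theorem 2.1** [Dupuis and Williams 1994]. *If $R$ is completely-S and every fluid path converges to the origin, then the SRBM is positive recurrent.*

**One-dimensional reflection.** For continuous $f$, let $\Gamma f(t)=f(t)+\max_{s\le t}(-f(s))^+$. Suppose that $z=f+y\ge 0$, where $y$ is the regulator of $z$. Then $z=\Gamma f$, and we call $f$ the *input* of $z$. For $s_0\le t$,
$$z(t)=\max\Big\{z(s_0)+f(t)-f(s_0),\ \max_{s_0\le s\le t}\big(f(t)-f(s)\big)\Big\},\tag{1}$$
$$y(t)-y(s_0)\le\max_{s_0\le s\le t}\big(f(s_0)-f(s)\big).\tag{2}$$
On any interval, the oscillation (maximum minus minimum) satisfies $\operatorname{osc}z\le\operatorname{osc}f$. The map $\Gamma$ is 2-Lipschitz for the supremum norm.

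**Rectified recurrences.** Positive parts of vectors and matrices are taken entrywise.

**Lemma 2.2.** *There is an $m\times m$ integer matrix $H$, with distinct coordinates* start, in *and* halt, *for which the following set $K$ is undecidable. A number $n\in\mathbb N$ belongs to $K$ iff the sequence*
$$x^{(0)}=e_{\rm start}+n\,e_{\rm in},\qquad x^{(i+1)}=(Hx^{(i)})^+$$
*has $x^{(i)}_{\rm halt}>0$ for some $i$.*

*Proof.* Fix a two-counter machine whose halting from counter values $(n,0)$ is undecidable [Minsky 1967]. Its instructions are increments, and tests that decrement a nonzero counter. Use a variable $s_q$ for each state, variables $c_1,c_2$, primed copies of all these, and a variable $z_q$ for each test state. Update them simultaneously as follows.

- Set $s'_q:=s_q$ and $c'_i:=c_i$. If $q$ tests counter $i$, set $z_q:=(s_q-c_i)^+$.
- Give weight $s'_q$ to an increment from $q$, weight $z_q$ to the zero branch from $q$, and weight $s'_q-z_q$ to the nonzero branch from $q$.
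- Set $s_q$ to the total weight of the transitions entering $q$.
- Set $c_i$ to $c'_i$, plus the weight of its increments, minus the weight of its decrements.

Two updates take the encoding of a configuration (one $s_q$ equal to 1, auxiliary variables 0) to the encoding of its successor. All resulting values are nonnegative, so each update is the positive part of a linear form. ∎

## 3. Rings and registers

### 3.1 The system

The SRBM has $d=4m+8$ coordinates:

- an *outer ring* $o_1,o_2,o_3$, with regulators $y_1,y_2,y_3$;
- an *inner ring* $k_1,k_2,k_3$, with regulators $u_1,u_2,u_3$;
- a vector $r$ of *registers*, consisting of three *layers* of sizes $m$, $2m$, $m$ and one *detector* $h$;
- a *booster* $b$.

Indices of rings and layers are read modulo 3.

A matrix $M$ couples the registers. Write $H=H^+-H^-$. If the three layers hold $x$, $(x',x'')$ and $x'''$, then $Mr$ has the components
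$$\text{layer 1: }\gamma x''',\qquad\text{layer 2: }(\gamma H^+x,\ \gamma H^-x),\qquad\text{layer 3: }\gamma(x'-x''),\qquad h:\ \gamma x_{\rm halt}.$$
The rational $\gamma>0$ is chosen so that all absolute row sums of $M$ are at most $1/100$.

For $\alpha\in[0,1]$, let $\xi=(\alpha e_{\rm start}+(1-\alpha)e_{\rm in})/100$. We place this vector in layer 1 and extend it by zero. Define
$$\xi^{(0)}=\xi,\qquad \xi^{(q+1)}=\gamma^3(H\xi^{(q)})^+,\qquad \mu=\max_q\xi^{(q)}_{\rm halt}.$$
By homogeneity, for $\alpha=1/(n+1)$ we have $\mu>0$ iff $n\in K$.

Let $\varepsilon>0$ and put $p=b-\varepsilon h$. Write $\Delta$ for increments over an arbitrary time interval, and $\ell$ for its length. The system is
$$\begin{aligned}
\Delta o_i&=\Delta W_{o_i}-\ell+\Delta y_i+2\Delta y_{i+1}+\mathbf 1_{i=3}\,\Delta p,\\
\Delta k_i&=\Delta W_{k_i}-\ell+\Delta u_i+\tfrac54\Delta u_{i+1}+\mathbf 1_{i=2}\,\tfrac54\Delta y_1,\\
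\Delta r_j&=\Delta W_j-(M\Delta r)_j+\xi_j\Delta y_1-\Delta y_3-\Delta u_{\lambda-1}-\Delta u_{\lambda+1}+\Delta Y_j\quad(r_j\text{ in layer }\lambda),\\
\Delta h&=\Delta W_h-(M\Delta r)_h-\Delta y_3+\Delta Y_h,\\
\Delta b&=\Delta W_b-\varepsilon\Delta y_3+\Delta Y_b.
\end{aligned}\tag{3}$$
Here $Y_j,Y_h,Y_b$ are the remaining regulators, and $W$ is a standard $d$-dimensional Brownian motion. Fluid paths correspond to $W=0$. Until Section 5, $W$ may be any continuous path.

Informally, the coordinates of a ring take turns at zero, and each turn is a *phase*. Outer phases all have about the same length $S$. Each inner phase is about four times shorter than the previous one.

The first outer phase loads $\xi$ and starts the inner ring. Each later inner phase moves the data to the next layer. By the end of the second outer phase the whole computation has been run, and $h$ records whether it halted. The third outer phase erases everything. Through $p$, the detector decreases the next value of $S$ and the booster increases it. The booster is needed because noise alone makes the detector positive.

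**Lemma 3.1.** *For all sufficiently small rational $\varepsilon>0$, system (3) is an SRBM with data $(\theta,\Sigma,R_0+\alpha R_1)$, where $\theta,\Sigma,R_0,R_1$ are rational and independent of $\alpha$. The matrix $R_0+\alpha R_1$ is a P-matrix for every $\alpha\in[0,1]$.*

*Proof.* The system has the form $\Delta Z=\Delta W-\ell c+A\,\Delta Z+B\,\Delta Y$. Only $B$ depends on $\alpha$, and it does so affinely. In the block order $(r,b,o,k)$, the matrix $A$ is triangular with diagonal blocks $-M,0,0,0$. So $L=(I-A)^{-1}$ exists, and the data are $\theta=-Lc$, $\Sigma=LL^{\mathsf T}$ and $R=LB$.

For $\varepsilon=0$, the matrix $R$ is triangular in the block order $(b,o,k,r)$. Its diagonal blocks are $1$, $I+2\Pi$, $I+\frac54\Pi$ and $(I+M)^{-1}$, where $\Pi$ is a cyclic permutation matrix of size 3. The principal minors of $I+a\Pi$ are $1$ and $1+a^3$, and $I+M$ is strictly diagonally dominant. Hence $R$ is a P-matrix. By continuity and compactness, this persists for small $\varepsilon$, uniformly in $\alpha$. ∎

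Constants hidden in $O(\cdot)$ depend only on $H$ and $\gamma$. We fix a rational $\varepsilon$ that is small enough for Lemma 3.1 and for finitely many comparisons below between a term $O(\varepsilon)$ and a positive constant. This choice does not depend on $\alpha$.

Call $W$ *$D$-tame* on an interval if each of its coordinates satisfies $|\Delta W|\le\varepsilon^2\ell+D$ on every subinterval.

**Lemma 3.2.** *Suppose that $W$ is $D$-tame on an interval of length $\ell$, and let $w=\varepsilon^2\ell+D$. On that interval,*
$$\Delta u_i,\ \Delta y_1,\ \Delta y_2\le\ell+w,\qquad \Delta y_3\le \ell+w+\operatorname{osc}p,$$
$$\operatorname{osc}p\le5\varepsilon\ell+2D,\qquad\operatorname{osc}r_j\le4\ell+7D\quad\text{for all registers}.$$
*In particular, fluid paths are Lipschitz.*

*Proof.* The bounds on the regulators follow from (2), since the other regulators enter the ring inputs with nonnegative coefficients. Let $\pi=\operatorname{osc}p$ and $\rho=\max_j\operatorname{osc}r_j$. Bounding each oscillation by that of the input gives
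$$\rho\le3.01\,\ell+4.01\,w+\pi+\rho/100,\qquad\pi\le w+\varepsilon(\ell+w+\pi)+\varepsilon\rho.$$
For small $\varepsilon$, these two inequalities imply the claims. ∎

### 3.2 Rings

Both rings have the form $\Delta z_i=-\ell+\Delta v_i+\Delta\eta_i+a\,\Delta\eta_{i+1}$, where $\eta$ denotes the regulators and $a\in\{2,\frac54\}$.

**Lemma 3.3** (One phase). *Let $z_{i+1}>0$ in the interior of an interval $I$, and let $z_i\le E$ at its beginning. Suppose that $|\Delta v_i|$ and $|\Delta v_{i-1}|$ are at most $6\varepsilon\ell+E$ on every subinterval. Then $z_i\le2E$ on $I$, and on every subinterval*
$$\Delta\eta_{i+1}=0,\qquad\Delta\eta_i=(1+O(\varepsilon))\ell+O(E),\qquad\Delta\eta_{i-1}=O(E),$$
$$\Delta z_{i-1}=(a-1+O(\varepsilon))\ell+O(E),\qquad\Delta z_{i+1}=-\ell+\Delta v_{i+1}+O(E).$$

*Proof.* The regulator $\eta_{i+1}$ is constant on $I$. So the input of $z_i$ has increments at most $E$, and (1) gives $z_i\le2E$. The equation for $z_i$ then gives $\Delta\eta_i$.

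Consequently the input of $z_{i-1}$ has increments $(a-1+O(\varepsilon))\ell+O(E)$, which is at least $-O(E)$. By (2), $\Delta\eta_{i-1}=O(E)$. The last two formulas follow from the ring equations. ∎

### 3.3 Registers

The registers satisfy $r_j=\Gamma(f_j-(Mr)_j)$. The *drive* $f$ consists of the constant $(I+M)r(0)$ and the terms in $W$, $y$ and $u$ from (3).

**Lemma 3.4.**

(a) *Each continuous drive $f$ determines a unique path $r$. For two drives, $\|r-r'\|_\infty\le3\|f-f'\|_\infty$.*

(b) *Suppose that layer $\lambda-1$ holds the vector $\rho$ and the other two layers are empty. Keep the drive of layer $\lambda$ constant. Subtract from the drives of the other two layers a continuous nondecreasing amount $s$, going from $0$ to at least $\|\rho\|_\infty$. Then every register in the layers moves monotonically. At the end, layer $\lambda$ holds $(M\rho)^+$ and the other layers are empty.*

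*Proof.* (a) The map $r\mapsto\Gamma(f-Mr)$ is a contraction with ratio $2/100$.

(b) By uniqueness, it suffices to exhibit a solution. Let layer $\lambda-1$ hold $(\rho_l-s)^+$, and let layer $\lambda+1$ stay empty. A register $r_j$ of layer $\lambda$ then has input $\sum_lM_{jl}\min(s,\rho_l)$.

Row $j$ of $M$ is either nonnegative or of the form $\gamma(e_l-e_{l'})$. In both cases this input is monotone in $s$, so $r_j$ equals its positive part. Finally, $r_j$ is $\frac1{100}$-Lipschitz in $s$. The inputs of layer $\lambda+1$ are therefore nonincreasing, and that layer does stay empty. ∎

## 4. Cleaning and retrying

### 4.1 Cleaning gadget

The regulator $y_3$ empties the registers and the booster, while the inner ring runs down by itself. The next lemma needs no assumption on their contents.

**Lemma 4.1** (Cleaning). *Let $W$ be $D$-tame on $[s_0,t]$. Suppose that on each interval $[s,t]$ with $s_0\le s\le t$,*
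$$\Delta y_1\le\tfrac25\ell+E,\qquad\Delta y_3\ge\tfrac14\ell-E.\tag{4}$$
*Let $F$ be the booster, a register, or the sum $k_1+k_2+k_3$. Then*
$$F(t)\le\big(F(s_0)-\tfrac\varepsilon5(t-s_0)\big)^++O(D+E).$$

*Proof.* On $[s,t]$, the input of $b$ has increment at most $(\varepsilon^2-\varepsilon/4)\ell+O(D+E)$. By Lemma 3.2, the input of a register has increment at most $(\varepsilon^2-0.25+0.004+0.04)\ell+O(D+E)$. In both cases (1) gives the claim.

Now let $F=k_1+k_2+k_3$. First consider an interval on which one fixed $k_j$ stays positive, and put $w=\varepsilon^2\ell+D$. We claim that $\sum_i\Delta u_i\le\ell+2w$.

We have $\Delta u_j=0$. If $u_{j+1}$ is also constant, the claim follows from Lemma 3.2. Otherwise, split the interval at the first time $\sigma$ when $u_{j+1}$ attains its final value. Then $k_{j+1}(\sigma)=0$. The equation for $k_{j+1}$ bounds $\Delta u_{j+1}+\Delta u_{j-1}$ on the first part by the length of that part plus $w$. On the second part only $u_{j-1}$ moves, and Lemma 3.2 applies. This proves the claim. Summing the three ring equations now gives
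$$\Delta F\le-\tfrac34\ell+8w+\tfrac54\Delta y_1.\tag{5}$$

Let $s$ be the last time in $[s_0,t]$ with $F(s)\le1000D$, or $s=s_0$ if there is none. If $D>0$, cut $[s,t]$ into pieces of length $250D$, the last possibly shorter. At the start of each piece some $k_j$ is at least $333D$, so it stays positive on that piece. Summing (5) and using (4), we get on $[s,t]$
$$\Delta F\le\big(-0.75+0.032+0.5+8\varepsilon^2\big)\ell+O(D+E)\le-\ell/5+O(D+E).$$
If $D=0$, every compact subinterval of $(s,t]$ splits into finitely many pieces to which (5) applies, and the same bound follows by continuity. This proves the lemma. ∎

### 4.2 Epochs

A state is *$(S,J)$-ready* if $o_1=0$, $o_2=S$ and all other coordinates are at most $J$. An $(S,0)$-ready state is called *clean*, with *amplitude* $S$.

Start in an $(S,J)$-ready state with $S>0$ and $W(0)=0$. Put $\tau_0=0$. For $i=1,2,3$, let $\tau_i$ be the first zero of $o_{i+1}$ at or after $\tau_{i-1}$, truncated at $4S$. The interval $[\tau_{i-1},\tau_i]$ is *outer phase $i$*, and $[0,\tau_3]$ is an *epoch*. We consider two regimes:

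- **(F)** $W=0$ and $D=J=0$.
- **(N)** $S\ge S_*$, $D=S^{1/10}$, $J=S^{1/5}$, and $W$ is $D$-tame on $[0,\tau_3]$.

Here $S_*$ is a sufficiently large constant, chosen after $\varepsilon$. Write $W_o$ for the noise of the outer ring, and define
$$g_i(o)=o_{i+1}+o_{i-1}-2o_i,\qquad\Phi=\sum_{i=1}^3g_i\big(W_o(\tau_i)-W_o(\tau_{i-1})\big).$$
Let $N$ be the maximum of $|W_j(t)|$ over all registers $j$ and all $t\le4S$.

**Proposition 4.2** (One epoch). *In both regimes the following hold.*

(a) *We have $\tau_i=(i+O(\varepsilon))S$, and $o_1+o_2+o_3\ge S/2$ throughout the epoch. The state at $\tau_3$ is $(S',O(D))$-ready, with $S'=(1+O(\varepsilon))S$.*

(b) *$S'=S+\Phi+3b(\tau_2)-3\varepsilon h(\tau_2)+O(J)$.*

(c) *In regime (F), $h(\tau_2)\ge\gamma\mu S/2$. In regime (N) with $\mu=0$, $h(\tau_2)\le3N+O(J\log S)$.*

*Proof.* **ad (a).** By Lemma 3.2, we can apply Lemma 3.3 with $E=3D$ to the three outer phases in turn. In phase $i$, the coordinate $o_{i+1}$ falls at rate $1+O(\varepsilon)$, and $o_{i-1}$ rises from $O(J)$ at rate $1+O(\varepsilon)$. Both estimates hold up to an additive error $O(D)$.

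Hence each phase has length $(1+O(\varepsilon))S$, and the truncation has no effect. We also obtain the lower bound on the sum, the estimate for $S'$, and $o_3(\tau_3)=O(D)$.

Up to $O(D)$, the regulator $y_3$ increases at rate $1+O(\varepsilon)$ in phase 3. The regulator $y_1$ does so in phase 1, increases by $O(D)$ in phase 2, and is constant in phase 3. So (4) holds for $s_0=0$ and $t=\tau_3$, with $E=O(D)$. By Lemma 4.1, the booster, the registers and the inner ring are $O(D)$ at time $\tau_3$.

**ad (b).** In the increment of $g_i(o)$, the terms in $\ell$ and $\Delta y_i$ cancel. During phase $i$ we have $\Delta y_{i+1}=0$ and $\Delta y_{i-1}=O(D)$. The coefficient of $\Delta p$ is $1$, $1$, $-2$ for $i=1,2,3$.

At $\tau_1$ and $\tau_2$, passing from $g_i$ to $g_{i+1}$ changes the value by $3(o_i-o_{i+1})=O(D)$. Also $g_1(o(0))=S+O(J)$ and $g_3(o(\tau_3))=S'+O(D)$. Summing over the phases gives
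$$S'=S+\Phi+3p(\tau_2)-p(0)-2p(\tau_3)+O(J).$$
Both $p(0)$ and $p(\tau_3)$ are $O(J)$.

**ad (c).** We follow $\nu$ inner phases. In regime (F), $\nu$ is arbitrary. In regime (N), take $\nu=\lceil\log_{100}S\rceil$, so that $J=o(5^{-\nu}S)$.

*The inner phases.* On $[0,\tau_2]$ we have
$$y_1(t)=(1+O(\varepsilon))\min(t,\tau_1)+O(D),\qquad y_3(t)=O(D).$$
Thus $k_2(t)\ge(\frac14-O(\varepsilon))t-O(D)$ for $t\le\tau_1$. So $k_2$ is positive on $(s_0,\tau_1]$ for some $s_0=O(D)$. At time $s_0$, all $k_i$ and $u_i$ are $O(J)$.

Put $T_0=0$, and let $T_1$ be the first zero of $k_2$ after $\tau_1$. Apply Lemma 3.3 from time $s_0$, with $i=1$ and $E=O(J)$. It gives $T_1=(\frac54+O(\varepsilon))S$ and $k_3(T_1)=(\frac14+O(\varepsilon))T_1+O(J)$. It also shows that $u_2$ and $u_3$ are $O(J)$ at $T_1$.

For $i\ge2$, let $T_i$ be the first zero of $k_{i+1}$ at or after $T_{i-1}$. On $[\tau_1,\tau_2]$ the regulator $y_1$ varies by $O(D)$, so Lemma 3.3 applies there with $E=O(D)$. As long as the phases remain in this interval, their lengths $L_i=T_i-T_{i-1}$ satisfy
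$$L_{i+1}=(\tfrac14+O(\varepsilon))L_i+O(J).$$
By induction, for $i\le\nu$,
$$5^{1-i}S-O(J)\le L_i\le1.26\cdot0.26^{\,i-1}S+O(J).$$
The phases do remain in the interval, because these upper bounds sum to at most $1.71S+O(\nu J)<\tau_2$. During inner phase $i\ge2$, the regulator $u_i$ increases by at least $5^{1-i}S/2$, and the other two increase by $O(D)$.

*An ideal drive.* On $[0,\tau_2]$, modify the drive of the registers as follows:

- delete the initial values, the noise and the term $y_3$;
- replace $y_1(t)$ by $y_1(\min(t,\tau_1))$;
- for each $i\le\nu$, delete the increments of $u_{i-1}$ and $u_{i+1}$ during inner phase $i$.

The drive changes by at most $N+O(\nu J)$ in the supremum norm.

Put $U=y_1(\tau_1)$, which lies in $[S/2,2S]$. Under the ideal drive, layer 1 rises to $U\xi$ during the first inner phase. The other layers have nonincreasing inputs and stay empty.

Lemma 3.4(b) then applies to phases $2,\dots,\nu$. Indeed, the content at $T_{i-1}$ has norm at most $100^{1-i}U$, which is at most $5^{1-i}S/2$. In particular, layer 1 holds $U\xi^{(q)}$ at time $T_{3q+1}$.

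Let $\bar x(t)$ be the ideal value of the halt register of layer 1. The ideal detector equals $\gamma(\max_{s\le t}\bar x(s)-\bar x(t))$. So at $T_\nu$ the ideal registers are within $O(100^{-\nu}S)$ of the state with empty layers and $h=\gamma\mu U$. The ideal drive leaves that state unchanged on $[T_\nu,\tau_2]$. Two applications of Lemma 3.4(a) yield
$$|h(\tau_2)-\gamma\mu U|\le3N+O(\nu J+100^{-\nu}S).$$
This proves the claim in regime (N). In regime (F), let $\nu\to\infty$. ∎

### 4.3 Clean states form an attractor

The next statement plays the role that the finite attractor has for lossy channels. Put $V=o_1+o_2+o_3$.

**Proposition 4.3.** *For every fluid path there is a time $t_1$ with the following property. For each $s\ge t_1$, the path is in a clean state of amplitude $O(V(s))$ at some time in $[s,s+O(V(s))]$.*

*Proof.* By Lemma 3.2, $|\dot p|\le5\varepsilon$ almost everywhere. While all $o_i$ are positive, they all decrease at rate at least $1-5\varepsilon$. Hence $\min_io_i=0$ from some time $t_0$ on.

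Consider a time after $t_0$ at which all derivatives exist. A coordinate that is zero at such a time has derivative zero. If $o\ne0$, choose $i$ with $o_i=0<o_{i+1}$. Then $\dot y_{i+1}=0$ and $\dot y_i=1+O(\varepsilon)$. This forces $\dot o_{i-1}>0$, hence $o_{i-1}>0$ and $\dot y_{i-1}=0$. It follows that $\dot V=O(\varepsilon)$. If $o=0$, then $\dot V=0$.

So on intervals after $t_0$ we have $\Delta V=O(\varepsilon\ell)$. Solving the outer equations for the regulators gives
$$\Delta y_i=\tfrac13\ell+\tfrac19\Delta(o_i-2o_{i+1}+4o_{i+2})+O(\varepsilon\ell).\tag{6}$$

Call $t\ge t_0$ a *pivot* if $o_1(t)=o_3(t)=0$. At a pivot, the linear form in (6) equals $-2V$ for $i=1$ and $4V$ for $i=3$. At all times it lies between $-2V$ and $4V$. Thus, on every interval $[s,t]$ with $s\ge t_0$ that ends at a pivot,
$$\Delta y_1\le(\tfrac13+O(\varepsilon))\ell,\qquad\Delta y_3\ge(\tfrac13-O(\varepsilon))\ell.$$
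By Lemma 4.1 with $D=E=0$, the state is clean at every pivot after some time $t_1$.

It remains to find a pivot soon after a given $s\ge t_1$. If $V(s)=0$, then $s$ is one. Otherwise (6) shows that each $y_i$ increases, and so each $o_i$ vanishes, within time $O(V(s))$. Wait for a zero of $o_3$, and then for the first zero of $o_1$. In between, $y_1$ is constant, so the input of $o_3$ is nonincreasing and $o_3$ stays at zero. We have reached a pivot within time $O(V(s))$, and its amplitude is $O(V(s))$. ∎

## 5. Undecidability results

**Theorem 5.1** (Stability of SRBMs). *There are a dimension $d$ and rational data $\theta,\Sigma,R_0,R_1$ such that $R_0+\alpha R_1$ is a P-matrix for all $\alpha\in[0,1]$, and such that the following hold for $\alpha=1/(n+1)$.*

(a) *If $n\in K$, every fluid path reaches the origin in finite time and stays there. The SRBM is positive recurrent.*

(b) *If $n\notin K$, there is an initial state from which, with probability at least $1/2$, the SRBM avoids a fixed neighborhood of the origin forever and tends to infinity. In particular, it is not positive recurrent.*

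We take the data of Lemma 3.1 and prove the two parts in turn.

**ad (a).** Here $\mu>0$. In an epoch of a fluid path started from a clean state, $b=0$ and $\Phi=0$. By Proposition 4.2, amplitude $S$ leads within time $4S$ to a clean state of amplitude at most $(1-\varepsilon\gamma\mu)S$. Summing the geometric series, the origin is reached within time $4S/(\varepsilon\gamma\mu)$.

Now take any fluid path. By Proposition 4.3, there is a constant $C$, depending on $n$, such that for each $s\ge t_1$ the path visits the origin during $[s,s+CV(s)]$.

Suppose that $V(t)>0$ at some time $t$ after such a visit. Let $t'$ be the last zero of $V$ before $t$. As $s$ decreases to $t'$, we have $V(s)\to0$, so eventually $[s,s+CV(s)]\subset(t',t)$. This contradicts the choice of $t'$.

Hence $V=0$ from the visit on. By Proposition 4.3, the path is then at the origin at all these times. Theorem 2.1 gives positive recurrence.

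**ad (b).** Here $\mu=0$. Consider an epoch starting in an $(S,S^{1/5})$-ready state with $S\ge S_*$. Call it *tame* if $W$ is $S^{1/10}$-tame on $[0,\tau_3]$. This event is determined at time $\tau_3$.

*Almost all epochs are tame.* For a standard one-dimensional Brownian motion $B$,
$$\Pr\big(\sup_t(B(t)-\varepsilon^2t)\ge x\big)=e^{-2\varepsilon^2x}.$$
Apply this with $x=D/3$ to each coordinate of $W$, with both signs, restarted at each integer time up to $4S$. Outside these events, comparing both ends of an interval with the integer time preceding its start gives $|\Delta W|\le\varepsilon^2\ell+2\varepsilon^2+2D/3$. So for large $S_*$,
$$\Pr(\text{not tame})\le2d(4S+1)e^{-2\varepsilon^2D/3}\le S^{-2}.\tag{7}$$

*The amplitude tends to grow.* Let $\beta=-\min_{t\le S}W_b(t)$. In a tame epoch, $\tau_2>S$ and $y_3(\tau_2)=O(D)$. So (1) gives $b(\tau_2)\ge W_b(\tau_2)+\beta-O(D)$. By Proposition 4.2, a tame epoch satisfies $S'\ge\max(S+G,\,S/2)$, where
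$$G=\Phi+3W_b(\tau_2)+3\beta-9\varepsilon N-C'S^{1/5}\log S$$
for a suitable constant $C'$.

The variable $G$ is defined on all paths, tame or not. The $\tau_i$ are stopping times bounded by $4S$. Hence $\Phi+3W_b(\tau_2)$ has mean $0$ and second moment $O(S)$. Moreover $\mathbb E\beta=\sqrt{2S/\pi}$, and both $\mathbb E\beta^2$ and $\mathbb EN^2$ are $O(S)$. For small $\varepsilon$ and large $S_*$, therefore,
$$\mathbb EG\ge\sqrt S,\qquad\mathbb EG^2=O(S).$$
For every real $x$ we have $1/\max(1+x,\frac12)\le1-x+2x^2$, and the right side is positive. Taking $x=G/S$ gives
$$\mathbb E\big[\mathbf 1_{\rm tame}/S'\big]\le S^{-1}-S^{-3/2}+O(S^{-2}).\tag{8}$$

*Retrying forever.* Start from the clean state of amplitude $S_0=2S_*$. Run successive epochs, with amplitudes $S_0,S_1,\dots$, until one *fails*, meaning that it is not tame or ends with amplitude below $S_*$. An epoch that does not fail ends in an $(S',S'^{1/5})$-ready state, by Proposition 4.2(a). Its end is a stopping time, so (7) and (8) apply to the next epoch, conditionally on the past.

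Let $F_j=S_*/S_j$ if none of the first $j$ epochs fails, and $F_j=1$ otherwise. As long as there has been no failure, (7) and (8) give
$$\mathbb E[F_{j+1}\mid\text{past}]\le F_j-\tfrac12S_*S_j^{-3/2}.$$
Thus $(F_j)$ is a nonnegative supermartingale with $F_0=1/2$. The probability that some epoch fails is at most $1/2$.

The same inequality shows that, almost surely on the event of no failure, $\sum_jS_j^{-3/2}<\infty$, and so $S_j\to\infty$. On this event each epoch lasts at least $2S_*$, so the epochs cover all times. During the epoch of amplitude $S_j$ we have $V\ge S_j/2\ge S_*/2$. This proves (b). ∎

**Corollary 5.2.** *In every sufficiently large fixed dimension, the following questions about rational data $(\theta,\Sigma,R)$ are undecidable, even when $R$ is a P-matrix.*

(a) *Is the SRBM positive recurrent?*

(b) *Does every fluid path converge to the origin?*

*Proof.* For the data of Theorem 5.1, both answers are positive iff $n\in K$. For (b) with $n\notin K$, use Theorem 2.1. To raise the dimension, add independent coordinates with drift $-1$ and normal reflection. ∎

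**Corollary 5.3.** *In these dimensions, the set of data defining positive recurrent SRBMs is not semialgebraic. It is not definable in any o-minimal expansion of the real field.*

*Proof.* The set $K$ is neither finite nor cofinite. So the set of $\alpha\in[0,1]$ giving positive recurrence has infinitely many connected components. An o-minimal structure defines only finite unions of points and intervals in $\mathbb R$. ∎

## 6. Conclusion

The stability criteria known up to dimension three have no effective extension to all dimensions. The general sufficient condition of Dupuis and Williams is itself undecidable. Both results come from restarting a computation after a cleaning step that works from every state.

Our dimension depends on a universal counter machine, and we have not tried to reduce it. The least dimension in which undecidability occurs remains unknown. A second question is whether the construction can be carried out in multiclass queueing networks with Poisson arrivals, exponential services and infinite buffers, where conservation of jobs restricts the available couplings.

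## References

- Baier, C., Bertrand, N., and Schnoebelen, Ph. 2007. Verifying nondeterministic probabilistic channel systems against ω-regular linear-time properties. *ACM Trans. Comput. Logic* 9(1). arXiv:cs/0511023.
- Bernard, A. and El Kharroubi, A. 1991. Régulations déterministes et stochastiques dans le premier « orthant » de $\mathbb R^n$. *Stochastics Stochastics Rep.* 34.
- Bramson, M. 2011. A positive recurrent reflecting Brownian motion with divergent fluid path. *Ann. Appl. Probab.* 21.
- Bramson, M., Dai, J. G., and Harrison, J. M. 2010. Positive recurrence of reflecting Brownian motion in three dimensions. *Ann. Appl. Probab.* 20.
- Cottle, R. W., Pang, J.-S., and Stone, R. E. 1992. *The Linear Complementarity Problem*. Academic Press.
- Dupuis, P. and Williams, R. J. 1994. Lyapunov functions for semimartingale reflecting Brownian motions. *Ann. Probab.* 22.
- El Kharroubi, A., Ben Tahar, A., and Yaacoubi, A. 2000. Sur la récurrence positive du mouvement brownien réfléchi dans l'orthant positif de $\mathbb R^n$. *Stochastics Stochastics Rep.* 68.
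- Gamarnik, D. 2002. On deciding stability of constrained homogeneous random walks and queueing systems. *Math. Oper. Res.* 27.
- Gamarnik, D. and Katz, D. 2009. On deciding stability of multiclass queueing networks under buffer priority scheduling policies. *Ann. Appl. Probab.* 19.
- Gamarnik, D. and Katz, D. 2015. The stability of the deterministic Skorokhod problem is undecidable. *Queueing Systems* 79.
- Harrison, J. M. and Reiman, M. I. 1981. Reflected Brownian motion on an orthant. *Ann. Probab.* 9.
- Harrison, J. M. and Williams, R. J. 1987. Brownian models of open queueing networks with homogeneous customer populations. *Stochastics* 22.
- Hobson, D. G. and Rogers, L. C. G. 1993. Recurrence and transience of reflecting Brownian motion in the quadrant. *Math. Proc. Cambridge Philos. Soc.* 113.
- Minsky, M. L. 1967. *Computation: Finite and Infinite Machines*. Prentice-Hall.
- Siegelmann, H. T. and Sontag, E. D. 1995. On the computational power of neural nets. *J. Comput. System Sci.* 50.
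- Taylor, L. M. and Williams, R. J. 1993. Existence and uniqueness of semimartingale reflecting Brownian motions in an orthant. *Probab. Theory Related Fields* 96.
- Williams, R. J. 1995. Semimartingale reflecting Brownian motions in the orthant. In *Stochastic Networks*, IMA Volumes in Mathematics and its Applications 71. Springer.
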